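\documentclass{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{question}[equation]{Question}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\renewcommand{\L}{\mathbb L}
\renewcommand{\P}{\mathbb P}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\set}[1]{\{#1\}}
\newcommand{\on}[1]{\operatorname{#1}}

\title[Motivic classes and $p$-local structure]{Motivic classes of classifying stacks of finite groups and $p$-local structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

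\begin{document}

\begin{abstract}
We give a formula, valid up to torsion for every finite group $G$, for the class of $BG$ in Ekedahl's Grothendieck ring of stacks over $\C$ in terms of the non-abelian $p$-subgroups of $G$. It shows that, up to torsion, this class depends only on the stable homotopy type of the classifying space of $G$, and is trivial when the Sylow subgroups of $G$ are abelian. The formula is deduced from exact relations, valid over every field, which also reduce the computation of the class to solvable groups.
\end{abstract}

\maketitle

\section{Introduction}
Let $k$ be a field and let $G$ be a finite group. T. Ekedahl \cite{Ek1,Ek2} attached to $G$ the class $\set{BG}$ of its classifying stack in the Grothendieck ring $K_0(\on{Stacks}_k)$; see Section~\ref{prelim}. Deciding whether $\set{BG}=1$ is a motivic counterpart of Noether's problem on the rationality of $V/G$, for $V$ a faithful representation of $G$.

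Ekedahl proved that $\set{BG}=1$ for the symmetric groups. I. Martino \cite{Mar} did the same for the finite subgroups of $\on{GL}_3(\C)$, and Martino and F. Scavia \cite{MS} for a large class of complex reflection groups. In the other direction, $\set{BG}\neq 1$ over $\C$ as soon as $\C(V)^G$ has non-zero unramified cohomology in degree $2$ (Ekedahl \cite[Theorem 5.1]{Ek2}) or in degree $3$ (Scavia \cite{Sca}).

The last two obstructions can be studied one prime at a time. By restriction and corestriction, their $p$-primary parts embed in those of a Sylow $p$-subgroup, and so they vanish when all Sylow subgroups are abelian. For the class itself, to our knowledge, no result of this kind was available. The known computations rest on the geometry of a well-chosen representation.

\begin{question}\label{question}
Is $\set{BG}\in K_0(\on{Stacks}_{\C})$ determined by the $p$-subgroups of $G$ and the conjugation maps between them? Is $\set{BG}=1$ when all Sylow subgroups of $G$ are abelian?
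\end{question}

We show that, up to torsion, both answers are affirmative. Call a finite group $L$ \emph{$p$-reduced} if $L=Q\rtimes D$, where $Q$ is a $p$-group and $D$ is a cyclic group of order prime to $p$ acting faithfully on $Q$. Let $\on{Inj}(Q,G)$ be the set of $G$-conjugacy classes of injective homomorphisms $Q\to G$. The group $D$ acts on this set, and we put
\[n_L(G):=|\on{Inj}(Q,G)^D|.\]
Let $\mc{R}_p$ be the set of isomorphism classes of $p$-reduced groups for which $Q$ is \emph{non-abelian}.

\begin{thm}\label{formula}
There are unique elements $\kappa_L\in K_0(\on{Stacks}_{\C})\otimes\Q$, for $p$ prime and $L\in\mc{R}_p$, such that every finite group $G$ satisfies
\[\set{BG}=1+\sum_p\sum_{L\in\mc{R}_p}n_L(G)\kappa_L\qquad\text{in }K_0(\on{Stacks}_{\C})\otimes\Q.\]
\end{thm}

For a given $G$, the sum has finitely many non-zero terms. The invariants used over $\C$ in \cite{Ek2} and \cite{Sca} take values in a torsion-free group, so the examples found there stay non-trivial after tensoring with $\Q$. In particular, D. Saltman's $p$-groups \cite{Sal} show that for each $p$ some $\kappa_L$ with $L\in\mc{R}_p$ is non-zero.

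Together with a theorem of J. Martino and S. Priddy \cite{MP}, Theorem~\ref{formula} shows that the motivic class is, up to torsion, an invariant of stable homotopy theory.

\begin{cor}\label{homotopy}
Let $G$ and $G'$ be finite groups. Assume that, for every prime $p$, either their $p$-fusion systems are isomorphic, or their $p$-completed topological classifying spaces are stably homotopy equivalent. Then $\set{BG}-\set{BG'}$ is a torsion element of $K_0(\on{Stacks}_{\C})$.
\end{cor}

\begin{cor}\label{abelian}
Let $G$ be a finite group whose Sylow subgroups of odd order are abelian, and whose Sylow $2$-subgroups are abelian, dihedral, semidihedral or generalized quaternion. Then $\set{BG}-1$ is a torsion element of $K_0(\on{Stacks}_{\C})$.
\end{cor}

Corollary~\ref{abelian} covers all groups of cube-free order, all groups with periodic cohomology, and $\on{SL}_2(\F_q)$, $\on{PSL}_2(\F_q)$ and $\on{PGL}_2(\F_q)$ for every $q$.

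Theorem~\ref{formula} is deduced from the following statement, which is exact and holds over every field. If $S$ is a finite $G$-set, then $\set{[S/G]}$ is the sum of the classes $\set{BH}$, with one stabilizer $H$ for each orbit. We write $\Z_p$ for the $p$-adic integers.

\begin{thm}\label{exact}
Let $k$ be a field, let $G$ be a finite group, and let $S$ and $S'$ be finite $G$-sets. If the $G$-modules $\Z_p[S]$ and $\Z_p[S']$ are isomorphic for every prime $p$, then $\set{[S/G]}=\set{[S'/G]}$ in $K_0(\on{Stacks}_k)$.
\end{thm}

\begin{cor}\label{solvable}
Over every field, $\set{BG}-1$ is an integral linear combination of the elements $\set{BH}-1$, where $H$ ranges over the solvable subgroups of $G$. In particular, if $\set{BH}=1$ for all such $H$, then $\set{BG}=1$.
\end{cor}

Theorem~\ref{exact} also removes the torsion ambiguity in some cases.

\begin{cor}\label{examples}
We have $\set{BG}=1$ in $K_0(\on{Stacks}_{\C})$ for the following groups $G$:
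\begin{enumerate}[label=(\alph*)]
\item $\F_p\rtimes\F_p^{\times}$, for every prime $p$;
\item $\on{PGL}_2(\F_p)$, for every prime $p$;
\item $M\rtimes\Z/23\Z$, for every finite abelian group $M$ of order prime to $23$.
\end{enumerate}
\end{cor}

Case (c) includes the Frobenius group $\Z/47\Z\rtimes\Z/23\Z$. Its invariant field involves the same non-principal ideals of $\Z[\zeta_{23}]$ that cause $\set{B(\Z/47\Z)}\neq 1$ over $\Q$; see \cite[Corollary 5.8]{Ek2}.

The starting point for Theorem~\ref{exact} is that isomorphic permutation lattices define isomorphic tori, whose classes were computed by K. R\"okaeus \cite{Rok}. This observation was recently used by Ganz \cite{Ganz}, and by E. Becerra and E. Lupercio \cite[\S 2]{BL}, to construct nilpotent and torsion classes of varieties. For a specific pair of $(\F_p^2\times\F_q^2)$-sets, they show that the difference of the associated classes is killed by an explicit monic polynomial in the Lefschetz class. We add two steps. First, we twist by an auxiliary symmetric group to obtain infinitely many relations, and a Vandermonde argument then eliminates the polynomial. Second, we induce to a symmetric group, where $p$-adic isomorphisms of permutation lattices become stable isomorphisms over $\Z$. The passage to Theorem~\ref{formula} is modelled on the use of Conlon's induction theorem in group cohomology and stable homotopy theory by P. Webb \cite{Webb} and by Martino and Priddy \cite{MP}.

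Our results have three limitations. The ring $K_0(\on{Stacks}_{\C})$ does have torsion \cite{BL}, and we do not know whether the torsion elements in Corollaries~\ref{homotopy} and~\ref{abelian} always vanish. We do not determine which $\kappa_L$ are non-zero. Finally, we prove nothing about the stable rationality of $V/G$, whose relation to the equality $\set{BG}=1$ was raised by B. Totaro \cite{Tot}.

\section{The Grothendieck ring of stacks}\label{prelim}
Let $k$ be a field. The group $K_0(\on{Stacks}_k)$ has a generator $\set{\mc{X}}$ for each algebraic stack $\mc{X}$ of finite type over $k$ with affine stabilizers, taken up to isomorphism. It has two kinds of relations. If $\mc{Y}\subseteq\mc{X}$ is closed, then $\set{\mc{X}}=\set{\mc{Y}}+\set{\mc{X}\setminus\mc{Y}}$. If $\mc{E}\to\mc{X}$ is a vector bundle of rank $r$, then $\set{\mc{E}}=\set{\A^r\times\mc{X}}$. The product of stacks makes it a ring, and we write $\L:=\set{\A^1}$. We use the following facts.
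\begin{enumerate}[label=(\roman*)]
\item The elements $\L$ and $\L^n-1$, for $n\geq 1$, are invertible \cite[Theorem 1.2]{Ek1}.
\item For the symmetric group $\Sigma_n$ we have $\set{B\Sigma_n}=1$ \cite[\S 4]{Ek2}. Hence products of symmetric groups also have class $1$.
\item Over $\C$, we have $\set{BG}=1$ if $G$ is abelian \cite[Proposition 3.2]{Ek2}, or if $G$ is a finite subgroup of $\on{GL}_3(\C)$ \cite[Theorem 2.4]{Mar}.
\end{enumerate}

\begin{lemma}\label{central}
Let $Z$ be a normal subgroup of a finite group $G$. Assume that some character $\chi:G\to k^{\times}$ is injective on $Z$. Then $\set{BG}=\set{B(G/Z)}$.
\end{lemma}

\begin{proof}
Let $G$ act on $\Gm$ through $\chi$. Then $[\Gm/G]$ is the complement of the zero section in a line bundle over $BG$, so its class is $(\L-1)\set{BG}$. The group $Z$ acts freely, and $G/Z$ acts on $\Gm/Z\cong\Gm$ through $\chi^{|Z|}$. Therefore the same class equals $(\L-1)\set{B(G/Z)}$.
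\end{proof}

\section{Burnside rings and permutation modules}
Let $G$ be a finite group. The Burnside ring $A(G)$ is the Grothendieck ring of finite $G$-sets. It is a free abelian group on the classes $[G/H]$, for $H$ up to conjugacy. The \emph{mark} at a subgroup $H$ is the ring homomorphism $\varphi_H:A(G)\to\Z$ given by $[S]\mapsto|S^H|$.

The matrix of marks is triangular with non-zero diagonal. Thus elements of $A(G)$ are determined by their marks, and in $A(G)\otimes\Q$ the marks at the conjugacy classes of subgroups can be prescribed arbitrarily. Moreover, let $\mc{F}$ be a set of subgroups closed under conjugation and passage to subgroups. If the marks of $b$ vanish outside $\mc{F}$, then $b$ is a combination of the $[G/H]$ with $H\in\mc{F}$.

A finite group is \emph{$p$-hypoelementary} if it has a normal $p$-subgroup with cyclic quotient. Equivalently, it is of the form $P\rtimes C$, with $P$ a $p$-group and $C$ cyclic of order prime to $p$. It is \emph{hypoelementary} if this holds for some $p$. We call $b\in A(G)$ a \emph{Conlon relation} if $\varphi_H(b)=0$ for all hypoelementary subgroups $H$ of $G$.

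\begin{thm}[Conlon, Dress]\label{conlon}
Let $G$ be a finite group.
\begin{enumerate}[label=(\alph*)]
\item For finite $G$-sets $S$ and $S'$, we have $\Z_p[S]\cong\Z_p[S']$ if and only if $|S^H|=|S'^H|$ for every $p$-hypoelementary subgroup $H$ of $G$.
\item There is an element $e\in A(G)$ with $\varphi_H(e)=1$ for $H$ solvable, and $\varphi_H(e)=0$ otherwise.
\end{enumerate}
\end{thm}

\begin{proof}
For (a), see \cite{Con} or \cite[\S 81]{CR}. For (b), see \cite{Dre}.
\end{proof}

We need two lemmas on symmetric groups. For $m\geq 1$, define
\[\tau_m:=\sum_{(m_1,\dots,m_r)}(-1)^{r-1}m_1\,[\Sigma_m/(\Sigma_{m_1}\times\dots\times\Sigma_{m_r})]\in A(\Sigma_m),\]
where the sum is over all sequences of positive integers with sum $m$.

\begin{lemma}\label{tau}
We have $\varphi_H(\tau_m)=m$ if $H$ is transitive on $\set{1,\dots,m}$, and $\varphi_H(\tau_m)=0$ otherwise. The coefficients of $\tau_m$ add up to $1$.
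\end{lemma}

\begin{proof}
Let $a_1,\dots,a_j$ be the sizes of the orbits of $H$. The mark is the sum of $(-1)^{r-1}|B_1|$ over all ordered partitions $(B_1,\dots,B_r)$ of $\set{1,\dots,m}$ into non-empty unions of orbits. The ordered partitions of a set with $i$ elements, counted with the sign $(-1)^{\text{number of blocks}}$, add up to $(-1)^i$. Summing first over $B_2,\dots,B_r$, we find
\[\varphi_H(\tau_m)=\sum_{I\subseteq\set{1,\dots,j}}(-1)^{j-|I|}\sum_{i\in I}a_i.\]
This is $m$ for $j=1$ and $0$ for $j>1$. By the orbit-counting lemma, the sum of the coefficients is the average of $\varphi_{\langle g\rangle}(\tau_m)$ over $g\in\Sigma_m$. There are $(m-1)!$ cycles of length $m$, so this average is $1$.
\end{proof}

Arguments with the genus of lattices over symmetric groups, similar in spirit to the next one, appear in \cite{BLB}.

\begin{lemma}\label{genus}
Let $S$ and $S'$ be finite $\Sigma_n$-sets such that $\Z_p[S]\cong\Z_p[S']$ for every prime $p$. Then $\Z[S\sqcup U]\cong\Z[S'\sqcup U]$ for some finite $\Sigma_n$-set $U$.
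\end{lemma}

\begin{proof}
Let $N$ be the direct sum of the modules $\Z[\Sigma_n/H]$ over all subgroups $H$, and let $\Lambda:=\on{End}_{\Sigma_n}(N)$. All irreducible representations of $\Sigma_n$ are defined over $\Q$. Hence $\Lambda$ is an order in a product of matrix algebras over $\Q$, indexed by the $r$ partitions $\lambda$ of $n$. Put $\Lambda_p:=\Lambda\otimes\Z_p$, and let $\on{Cl}(\Lambda)$ be the kernel of $K_0(\Lambda)\to\prod_pK_0(\Lambda_p)$. By Fr\"ohlich's formula \cite[\S\S 39, 49]{CR},
\[\on{Cl}(\Lambda)\cong J^r\Big/\Big((\Q^{\times})^r\cdot\prod_p\on{nr}(\Lambda_p^{\times})\Big).\]
Here $J=\Q^{\times}\cdot\prod_p\Z_p^{\times}$ is the group of finite id\`eles of $\Q$, and $\on{nr}$ is the reduced norm.

Let $\mu$ be a partition of $n$, with Young subgroup $\Sigma_{\mu}$, and let $u\in\Z_p^{\times}$. Consider the unit of $\Lambda_p$ that acts by $u$ on the summand $\Z_p[\Sigma_n/\Sigma_{\mu}]$ and by $1$ on the other summands. Its reduced norm is $(u^{K_{\lambda\mu}})_{\lambda}$, where the Kostka number $K_{\lambda\mu}$ is the multiplicity of the irreducible representation $\lambda$ in $\Q[\Sigma_n/\Sigma_{\mu}]$. The matrix $(K_{\lambda\mu})$ is unitriangular. Therefore $\on{nr}(\Lambda_p^{\times})=(\Z_p^{\times})^r$ for all $p$, and $\on{Cl}(\Lambda)=0$.

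The modules $\Z[S]$ and $\Z[S']$ are direct summands of powers of $N$. Thus $P:=\on{Hom}_{\Sigma_n}(N,\Z[S])$ and $P':=\on{Hom}_{\Sigma_n}(N,\Z[S'])$ are projective right $\Lambda$-modules, and $-\otimes_{\Lambda}N$ recovers $\Z[S]$ and $\Z[S']$ from them. By assumption $[P]-[P']$ lies in $\on{Cl}(\Lambda)=0$. So $P\oplus\Lambda^j\cong P'\oplus\Lambda^j$ for some $j$, whence $\Z[S]\oplus N^j\cong\Z[S']\oplus N^j$.
\end{proof}

\section{Proof of Theorem \ref{exact}}
In this section $k$ is arbitrary. For a $k$-scheme $Y$ of finite type with an action of a finite group $G$, we define an additive map
\[\beta_Y^G:A(G)\to K_0(\on{Stacks}_k),\qquad [S]\mapsto\set{[(S\times Y)/G]}.\]
It sends $[G/H]$ to $\set{[Y/H]}$. We omit $Y$ when $Y=\on{Spec}k$. Applying $\beta_Y^G$ to coefficients gives a map $A(G)[t]\to K_0(\on{Stacks}_k)[t]$, which we denote in the same way.

Let $S$ be a finite $G$-set. A \emph{monomial representation of type $S$} is a representation $V=\bigoplus_{s\in S}V_s$ of $G$, where the $V_s$ are lines and $gV_s=V_{gs}$. We write $V^{\circ}\subseteq V$ for the open subscheme where all coordinates are non-zero. The next lemma is a variant of R\"okaeus's computation \cite{Rok}; compare \cite[Lemma 2.2]{BL}.

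\begin{lemma}\label{monomial}
Let $S$ be a finite $G$-set.
\begin{enumerate}[label=(\alph*)]
\item There is a unique $P_S\in A(G)[t]$ whose mark at each subgroup $H$ is $\prod_O(t^{|O|}-1)$, where $O$ ranges over the $H$-orbits in $S$. It has the form $P_S=t^{|S|}-[S]t^{|S|-1}+\cdots$.
\item For every monomial representation $V$ of type $S$ and every $Y$ as above,
\[\set{[(V^{\circ}\times Y)/G]}=\beta_Y^G(P_S)(\L).\]
\end{enumerate}
\end{lemma}

\begin{proof}
We argue by induction on $|S|$, for all groups at once. Put
\[P_S:=t^{|S|}-\sum_I\on{Ind}_{G_I}^GP_I,\]
where $I$ ranges over representatives of the $G$-orbits of proper subsets of $S$, and $G_I$ is the stabilizer of $I$. The mark of the sum at $H$ is the sum of $\prod_{O\subseteq I}(t^{|O|}-1)$ over all proper $H$-stable subsets $I$ of $S$. Expanding $t^{|S|}=\prod_O(1+(t^{|O|}-1))$, we see that $P_S$ has the required marks. Uniqueness and the two leading coefficients can be read off from the marks. This proves (a).

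The stack $[(V\times Y)/G]$ is a vector bundle over $[Y/G]$, so its class is $\L^{|S|}\set{[Y/G]}$. Stratify $V$ by the $G$-orbit of the support of a vector. The stratum of $I$ contributes the stack $[(V_I^{\circ}\times Y)/G_I]$, where $V_I=\bigoplus_{s\in I}V_s$. Now (b) follows from the inductive hypothesis and the identity $\beta_Y^G\circ\on{Ind}_{G_I}^G=\beta_Y^{G_I}$.
\end{proof}

\begin{prop}\label{integral}
Let $S$ and $S'$ be finite $G$-sets such that $\Z[S]\cong\Z[S']$ as $G$-modules. Then $\beta_Y^G([S])=\beta_Y^G([S'])$ for every $Y$.
\end{prop}

\begin{proof}
Let $n:=|S|=|S'|$, and consider the polynomial
\[F:=\beta_Y^G(P_S-P_{S'})\in K_0(\on{Stacks}_k)[t].\]
Its degree is less than $n$, and its coefficient of $t^{n-1}$ is $\beta_Y^G([S'])-\beta_Y^G([S])$. We show that $F=0$.

Let $m\geq 1$ be prime to $|G|$. Put $\Omega:=\set{1,\dots,m}$ and $\Gamma:=G\times\Sigma_m$. We let $\Gamma$ act on $Y$ through $G$, and we map $A(G)$ and $A(\Sigma_m)$ to $A(\Gamma)$ by inflation. The $\Gamma$-modules $\Z[S\times\Omega]$ and $\Z[S'\times\Omega]$ are isomorphic, so there is a $\Gamma$-equivariant isomorphism of tori
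\[\Gm^{S\times\Omega}\cong\Gm^{S'\times\Omega}.\]
For a finite $\Sigma_m$-set $U$, apply Lemma~\ref{monomial}(b) to the two permutation representations of $\Gamma$ and to the scheme $U\times Y$. We obtain
\[\beta_Y^{\Gamma}([U]P_{S\times\Omega})(\L)=\beta_Y^{\Gamma}([U]P_{S'\times\Omega})(\L).\]
By linearity in $[U]$,
\begin{equation}\label{twisted}
\beta_Y^{\Gamma}\big(\tau_m(P_{S\times\Omega}-P_{S'\times\Omega})\big)(\L)=0.
\end{equation}

We claim that
\begin{equation}\label{adams}
\tau_mP_{S\times\Omega}(t)=\tau_mP_S(t^m)\qquad\text{in }A(\Gamma)[t],
\end{equation}
and likewise for $S'$. We compare marks at a subgroup $H$ of $\Gamma$. If $H$ is not transitive on $\Omega$, both marks vanish by Lemma~\ref{tau}. Suppose that $H$ is transitive on $\Omega$, and let $O$ be an $H$-orbit in $S$. Each $H$-orbit in $O\times\Omega$ surjects onto both $O$ and $\Omega$, so its size is divisible by $|O|$ and by $m$. These numbers are coprime, because $|O|$ divides $|G|$. Thus $O\times\Omega$ is a single orbit, and \eqref{adams} follows from Lemma~\ref{monomial}(a).

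Let $H$ be a subgroup of $G$ and let $\Sigma_{\mu}$ be a Young subgroup of $\Sigma_m$. By fact (ii) of Section~\ref{prelim},
\[\beta_Y^{\Gamma}([\Sigma_m/\Sigma_{\mu}][G/H])=\set{B\Sigma_{\mu}}\set{[Y/H]}=\set{[Y/H]}.\]
As the coefficients of $\tau_m$ add up to $1$, we get $\beta_Y^{\Gamma}(\tau_mb)=\beta_Y^G(b)$ for all $b\in A(G)$. Combining this with \eqref{twisted} and \eqref{adams}, we conclude that
\[F(\L^m)=0\qquad\text{for every $m\geq 1$ prime to $|G|$.}\]

Choose $n$ such integers $m_1<\dots<m_n$. The Vandermonde determinant
\[\prod_{i<j}(\L^{m_j}-\L^{m_i})=\prod_{i<j}\L^{m_i}(\L^{m_j-m_i}-1)\]
is invertible in $K_0(\on{Stacks}_k)$. Therefore $F=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{exact}]
Embed $G$ in some $\Sigma_n$. Replacing $S$ and $S'$ by the induced $\Sigma_n$-sets preserves the assumption and does not change the quotient stacks. We may thus assume that $G=\Sigma_n$. Let $U$ be as in Lemma~\ref{genus}. Proposition~\ref{integral}, with $Y=\on{Spec}k$, gives
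\[\set{[S/G]}+\set{[U/G]}=\set{[S'/G]}+\set{[U/G]}.\qedhere\]
\end{proof}

It is convenient to restate the theorem. Let $h$ be a function on isomorphism classes of finite groups, with values in an abelian group. For each $G$ we extend it additively to $A(G)$ by $h([G/H]):=h(H)$. We say that $h$ is a \emph{Conlon function} if it vanishes on all Conlon relations of all finite groups.

The constant function $1$ counts orbits, so it is a Conlon function by the orbit-counting lemma. By Theorems~\ref{conlon}(a) and~\ref{exact},
\begin{equation}\label{f}
f(G):=\set{BG}-1
\end{equation}
is a Conlon function with values in $K_0(\on{Stacks}_k)$.

\begin{proof}[Proof of Corollary~\ref{solvable}]
Let $e\in A(G)$ be as in Theorem~\ref{conlon}(b). Hypoelementary groups are solvable, so $[G/G]-e$ is a Conlon relation, and $f(G)=f(e)$. The marks of $e$ vanish at non-solvable subgroups. Hence $e$ is an integral combination of the $[G/H]$ with $H$ solvable.
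\end{proof}

\section{Proof of Theorem \ref{formula}}
From now on $k=\C$. We write $K:=K_0(\on{Stacks}_{\C})$ and $K_{\Q}:=K\otimes\Q$, and we let $f$ be as in \eqref{f}. We first obtain a formula that involves all $p$-reduced groups, including the trivial group. We then show that those with abelian $Q$ do not contribute.

Let $L=Q\rtimes D$ be $p$-reduced, and let $\alpha\in\on{Aut}(Q)$ be induced by a generator of $D$. Inner automorphisms of $Q$ act trivially on $\on{Inj}(Q,G)$, so $n_L$ depends only on the isomorphism class of $L$. Let $E_L(G)$ be the set of pairs $(\rho,g)$, where $\rho:Q\to G$ is an injective homomorphism, $g\in G$, and $g\rho(x)g^{-1}=\rho(\alpha(x))$ for all $x\in Q$. Each class in $\on{Inj}(Q,G)^D$ accounts for exactly $|G|$ pairs. Hence
\begin{equation}\label{pairs}
n_L(G)=|E_L(G)|/|G|.
\end{equation}
If $L'=Q'\rtimes D'$ is also $p$-reduced, we write $L\prec L'$ when $(|Q|,|L|)$ is smaller than $(|Q'|,|L'|)$ in the lexicographic order. Up to isomorphism, each $L'$ has finitely many predecessors.

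\begin{lemma}\label{nL}
Let $L$ and $L'$ be $p$-reduced.
\begin{enumerate}[label=(\alph*)]
\item The function $n_L$ is a Conlon function.
\item If $N$ is a normal subgroup of $G$ of order prime to $p$, then $n_L(G)=n_L(G/N)$.
\item We have $n_L(L)>0$. If $n_L(L')\neq 0$, then $L\prec L'$ or $L\cong L'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $S$ be a finite $G$-set. Count in two ways the triples $(s,\rho,g)$ with $s\in S$ and $(\rho,g)\in E_L(G_s)$, where $G_s$ is the stabilizer of $s$. By \eqref{pairs}, we get
\begin{equation}\label{nL-marks}
n_L([S])=\frac{1}{|G|}\sum_{(\rho,g)\in E_L(G)}\big|S^{\langle\rho(Q),g\rangle}\big|.
\end{equation}
Each group $\langle\rho(Q),g\rangle$ is $p$-hypoelementary.

(b) Let $\bar\rho:Q\to G/N$ be injective. Its lifts to $G$ correspond to the Sylow $p$-subgroups of the preimage of $\bar\rho(Q)$. Thus lifts exist, and they are conjugate under $N$. It follows that $\on{Inj}(Q,G)\to\on{Inj}(Q,G/N)$ is a $D$-equivariant bijection.

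(c) The inclusion of $Q$ in $L$ shows that $n_L(L)>0$. Let $(\rho,g)\in E_L(L')$. Then $\rho(Q)\subseteq Q'$, and we may assume that equality holds, since otherwise $L\prec L'$. The automorphism of $Q'$ induced by $g$ then has order prime to $p$. So we may replace $g$ by its prime-to-$p$ part. Now $g$ is conjugate to an element of $D'$, and therefore $\langle g\rangle$ acts faithfully on $Q'$. Hence $L\cong Q'\rtimes\langle g\rangle\subseteq L'$.
\end{proof}

Fix a prime $p$. By Lemma~\ref{nL}(c), there are unique elements $\kappa_L\in K_{\Q}$, indexed by the isomorphism classes of all $p$-reduced groups, such that the function
\[f_p(G):=\sum_{L\ p\text{-reduced}}n_L(G)\kappa_L\]
agrees with $f$ on $p$-reduced groups. By Lemma~\ref{nL}, $f_p$ is a Conlon function, and
\begin{equation}\label{quotient}
f_p(G)=f_p(G/N)\qquad\text{if $N$ is normal in $G$ and $p\nmid|N|$.}
\end{equation}
Cyclic $p$-groups, including the trivial one, are $p$-reduced, and $f$ vanishes on them. Therefore
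\begin{equation}\label{cyclic}
f_p(G)=0\qquad\text{if $G/N$ is a cyclic $p$-group for some $N$ as in \eqref{quotient}.}
\end{equation}

\begin{prop}\label{decomposition}
For every finite group $G$, we have $f(G)=\sum_pf_p(G)$ in $K_{\Q}$.
\end{prop}

\begin{proof}
By \eqref{cyclic}, only the primes dividing $|G|$ contribute. So $h:=f-\sum_pf_p$ is a well-defined Conlon function with values in $K_{\Q}$. We show that $h(G)=0$ by induction on $|G|$.

Assume that $G$ is not hypoelementary. Let $b\in A(G)\otimes\Q$ have mark $1$ at $G$ and mark $0$ at all proper subgroups. A non-zero multiple of $b$ is a Conlon relation, and the coefficient of $[G/G]$ in $b$ is $1$. Hence $h(G)$ is a linear combination of values of $h$ at proper subgroups, and these vanish.

Assume now that $G=P\rtimes C$, with $P$ a $p$-group and $C$ cyclic of order prime to $p$. By \eqref{cyclic}, $f_q(G)=0$ for all primes $q\neq p$. Let $Z\subseteq C$ be the kernel of the action on $P$. Then $Z$ is central in $G$, and $G/Z$ is $p$-reduced. A faithful character of $C$ gives a character of $G$ that is injective on $Z$. By \eqref{quotient} and Lemma~\ref{central},
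\[f_p(G)=f_p(G/Z)=f(G/Z)=f(G).\qedhere\]
\end{proof}

Let $C$ be a finite cyclic group, and put $\Lambda:=\Z[C]$. The group $\on{Pic}(\Lambda)$ is finite, and we write it additively. Let $M$ be a finite $C$-module of order prime to $|C|$, and choose an exact sequence of $\Lambda$-modules
\begin{equation}\label{presentation}
0\to N\to\Lambda^n\to\on{Hom}(M,\C^{\times})\to 0.
\end{equation}
At the primes dividing $|C|$, the module $N$ agrees with $\Lambda^n$. Away from them, $\Lambda$ is regular of dimension one and $N$ is torsion-free. So $N$ is projective of rank $n$, and we define
\[x(M):=[\det N]\in\on{Pic}(\Lambda).\]
By Schanuel's lemma, this does not depend on \eqref{presentation}. Clearly $x(M\oplus M')=x(M)+x(M')$.

Given an integer $d>1$ divisible by $|C|$, every class in $\on{Pic}(\Lambda)$ is of the form $x(M)$ with $|M|$ prime to $d$. Indeed, let $I$ be an invertible module. The finite ring $\Lambda/d\Lambda$ has trivial Picard group, so some homomorphism $I\to\Lambda$ is bijective modulo $d$. It is then injective, and its cokernel is finite of order prime to $d$.

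\begin{lemma}\label{pic}
There is a function $\phi:\on{Pic}(\Lambda)\to K$ such that $f(M\rtimes C)=\phi(x(M))$ for every finite $C$-module $M$ of order prime to $|C|$.
\end{lemma}

\begin{proof}
Write $\Lambda^n=\Z[S]$, where $S$ is the disjoint union of $n$ copies of $C$. Dualizing \eqref{presentation}, we get a $C$-equivariant exact sequence
\[1\to M\to\Gm^S\to T\to 1,\]
where $T$ is the torus with character module $N$. The group $G:=M\rtimes C$ acts on $\A^S$ by a monomial representation of type $S$. For every finite $C$-set $U$ we have $[(T\times U)/C]\cong[(\Gm^S\times U)/G]$. By Lemma~\ref{monomial}(b) and linearity,
\begin{equation}\label{torus}
\beta_T^C(b)(\L)=\beta^G(bP_S)(\L)\qquad\text{for all }b\in A(C)[t],
\end{equation}
where $bP_S$ is inflated from $C$ to $G$.

Multiplication by $P_S$ on the free $\Z[t]$-module $A(C)[t]$ has determinant $\delta:=\prod_H\varphi_H(P_S)$, which is a product of polynomials of the form $t^j-1$. Hence $bP_S=\delta$ for some $b\in A(C)[t]$, depending only on $C$ and $n$. By \eqref{torus},
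\[\set{BG}=\delta(\L)^{-1}\beta_T^C(b)(\L).\]
Thus $\set{BG}$ depends only on the isomorphism class of $N$.

Suppose that $x(M)=x(M')$. We may choose sequences \eqref{presentation} for $M$ and $M'$ with the same $n\geq 1$. Since $\Lambda$ has dimension one, Serre's splitting theorem \cite{Ser} gives $N\cong\Lambda^{n-1}\oplus\det N$, and likewise for the second kernel $N'$. So $N\cong N'$, and $f(M\rtimes C)=f(M'\rtimes C)$.
\end{proof}

\begin{prop}\label{metabelian}
Let $C$ be a finite cyclic group, and let $M$ be a finite $C$-module of order prime to $|C|$. Then $f(M\rtimes C)=0$ in $K_{\Q}$.
\end{prop}

\begin{proof}
Let $x_1,x_2\in\on{Pic}(\Lambda)$. Choose modules $M_i$ with $x(M_i)=x_i$, such that $|M_1|$, $|M_2|$ and $|C|$ are pairwise coprime. For every prime $p$ we have
\[f_p((M_1\oplus M_2)\rtimes C)=f_p(M_1\rtimes C)+f_p(M_2\rtimes C).\]
Indeed, by symmetry we may assume that $p\nmid|M_2|$. Then the left side equals $f_p(M_1\rtimes C)$ by \eqref{quotient}, and $f_p(M_2\rtimes C)=0$ by \eqref{cyclic}.

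Summing over $p$, and using Proposition~\ref{decomposition} and Lemma~\ref{pic}, we find that $\phi(x_1+x_2)=\phi(x_1)+\phi(x_2)$ in $K_{\Q}$. A homomorphism from the finite group $\on{Pic}(\Lambda)$ to $K_{\Q}$ is zero.
\end{proof}

\begin{lemma}\label{vanishing}
Let $\mc{Q}$ be a class of $p$-groups closed under isomorphism and passage to subgroups. Assume that $f(L)=0$ in $K_{\Q}$ for every $p$-reduced group $L=Q\rtimes D$ with $Q\in\mc{Q}$. Then $\kappa_L=0$ for all such $L$.
\end{lemma}

\begin{proof}
Let $L'=Q'\rtimes D'$ with $Q'\in\mc{Q}$. We have $\sum_Ln_L(L')\kappa_L=f(L')=0$. If $n_L(L')\neq 0$, then $Q$ embeds in $Q'$, so $Q\in\mc{Q}$. We conclude by Lemma~\ref{nL}(c) and induction with respect to $\prec$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{formula}]
By Proposition~\ref{metabelian} and Lemma~\ref{vanishing}, $\kappa_L=0$ whenever $Q$ is abelian. The formula is now Proposition~\ref{decomposition}.

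For uniqueness, evaluate the formula at $G\in\mc{R}_p$. The Sylow subgroups of $G$ at the other primes are cyclic, so only the terms with $L\in\mc{R}_p$ remain. By Lemma~\ref{nL}(c), the resulting equations determine the $\kappa_L$ inductively.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{homotopy}]
It suffices to show that $n_L(G)=n_L(G')$ for every prime $p$ and every $p$-reduced $L=Q\rtimes D$. By Sylow's theorem, the $D$-set $\on{Inj}(Q,G)$ is determined by the $p$-fusion system of $G$. This settles the first case.

In the second case, let $\on{Rep}(Q,G)$ be the set of $G$-conjugacy classes of all homomorphisms $Q\to G$. By \cite[Theorem 1.1]{MP}, the $\on{Out}(Q)$-modules $\F_p[\on{Rep}(Q,G)]$ and $\F_p[\on{Rep}(Q,G')]$ are isomorphic, for every $p$-group $Q$. Evaluating Brauer characters at a generator of $D$, we get $|\on{Rep}(Q,G)^D|=|\on{Rep}(Q,G')^D|$. Sorting homomorphisms by their kernels gives
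\[|\on{Rep}(Q,G)^D|=\sum_N|\on{Inj}(Q/N,G)^D|,\]
where $N$ ranges over the $D$-stable normal subgroups of $Q$. The term $N=1$ is $n_L(G)$. The other terms are of the same form for smaller $p$-groups, with $D$ replaced by its image in $\on{Aut}(Q/N)$. We conclude by induction on $|Q|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{abelian}]
If the Sylow $p$-subgroups of $G$ are abelian, then $n_L(G)=0$ for all $L\in\mc{R}_p$. Let $\mc{Q}$ consist of the cyclic, dihedral, semidihedral and generalized quaternion $2$-groups, including $(\Z/2\Z)^2$. This class is closed under passage to subgroups. Its only members with non-trivial automorphisms of odd order are $(\Z/2\Z)^2$ and the quaternion group of order $8$.

The corresponding $2$-reduced groups are therefore the members of $\mc{Q}$, the alternating group $A_4$, and $\on{SL}_2(\F_3)$. All of them embed in $\on{GL}_3(\C)$, so $f$ vanishes on them. By Lemma~\ref{vanishing}, every term of the sum in Theorem~\ref{formula} is zero.
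\end{proof}

\begin{rmk}
The $p$-part $f_p(G)$ satisfies the analogue of Webb's formula for group cohomology \cite{Webb}. Let $\Delta$ be the simplicial complex of chains of non-trivial $p$-subgroups of $G$. If a subgroup $H$ has a non-trivial normal $p$-subgroup $P$, then $\Delta^H$ is contractible, by means of $P'\subseteq P'P\supseteq P$. So \eqref{nL-marks} gives
\[f_p(G)=\sum_{\sigma}(-1)^{\dim\sigma}f_p(G_{\sigma}),\]
where $\sigma$ ranges over representatives of the $G$-orbits of simplices of $\Delta$, and $G_{\sigma}$ is the stabilizer of $\sigma$.
\end{rmk}

\section{Proof of Corollary \ref{examples}}
In this section all equalities hold in $K$, without tensoring with $\Q$. For $p\leq 3$ the groups in (a) and (b) are symmetric groups, so we assume that $p\geq 5$.

\begin{proof}[Proof of (a)]
View $B:=\F_p\rtimes\F_p^{\times}$ as the normalizer of a Sylow $p$-subgroup of $\Sigma_p$, and put $D:=\F_p^{\times}$. Consider
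\[a:=p[B/B]-p[B/D]+[B/1]\in A(B).\]
Its mark is $p$ at the subgroups of order divisible by $p$, and $0$ at the others.

By a theorem of Galois, a solvable subgroup of $\Sigma_p$ of order divisible by $p$ has a normal Sylow $p$-subgroup. It therefore lies in exactly one conjugate of $B$, and $B$ is self-normalizing. Moreover, a subgroup of $\Sigma_p$ is transitive if and only if its order is divisible by $p$. By Lemma~\ref{tau}, it follows that $\tau_p-\on{Ind}_B^{\Sigma_p}a$ is a Conlon relation.

Let $\mu$ be a partition of $p$ with $r$ parts, admitting $w$ distinct orderings. The coefficient of $[\Sigma_p/\Sigma_{\mu}]$ in $\tau_p$ is the integer $(-1)^{r-1}wp/r$. It is divisible by $p$ for $r<p$, and equal to $1$ for $r=p$. Hence $\tau_p=[\Sigma_p/1]+py$, where $y$ is an integral combination of the $[\Sigma_p/\Sigma_{\mu}]$. Dividing by $p$ in $A(\Sigma_p)$, we see that
\[y-[\Sigma_p/B]+[\Sigma_p/D]\]
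is a Conlon relation. Since $f(y)=0$, we obtain $f(B)=f(D)=0$.
\end{proof}

\begin{proof}[Proof of (b)]
Let $G:=\on{PGL}_2(\F_p)$. The group $B$ above is the stabilizer in $G$ of a point of $\P^1(\F_p)$. Put $b:=[G/G]-[G/B]$, and let $e$ be as in Theorem~\ref{conlon}(b). Then $b-eb$ is a Conlon relation, so $f(G)-f(B)=f(eb)$.

Two distinct subgroups of order $p$ of $G$ generate the non-solvable group $\on{PSL}_2(\F_p)$. Hence a solvable subgroup of order divisible by $p$ has a normal Sylow $p$-subgroup, and fixes exactly one point of $\P^1(\F_p)$. Thus the marks of $eb$ vanish at all subgroups of order divisible by $p$, and $eb$ is a combination of the $[G/H]$ with $p\nmid|H|$.

By Dickson's classification, such an $H$ is cyclic, dihedral, or isomorphic to $A_4$, $\Sigma_4$ or $A_5$. In each case it embeds in $\on{GL}_3(\C)$. Therefore $f(eb)=0$, and $f(G)=f(B)=0$.
\end{proof}

\begin{proof}[Proof of (c)]
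Let $C:=\Z/23\Z$. We must show that the function $\phi$ of Lemma~\ref{pic} is zero. By \cite{Rim}, $\on{Pic}(\Z[C])$ is the class group of $\Z[\zeta_{23}]$, which has order $3$. Also $\phi(0)=f(C)=0$.

Let $\ell\in\set{2,3}$. Then $\ell$ has order $11$ modulo $23$, so it is the product of two complex conjugate primes of $\Z[\zeta_{23}]$, each of residue degree $11$. Their norms to $\Q(\sqrt{-23})$ are the eleventh powers of the primes above $\ell$ in that field. The latter primes have order $3$ in the class group. Hence the two primes of $\Z[\zeta_{23}]$ above $\ell$ represent the two non-zero elements of $\on{Pic}(\Z[C])$.

Let $x_2,x_3\in\on{Pic}(\Z[C])$ be non-zero. By the above, there are simple $C$-modules $M_{\ell}$ of order $\ell^{11}$ with $x(M_{\ell})=x_{\ell}$. Put $G_{\ell}:=M_{\ell}\rtimes C$. The group $C$ acts freely on the set of hyperplanes of $M_{\ell}$. Letting $W$ range over representatives of the orbits, define
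\[b_{\ell}:=[G_{\ell}/G_{\ell}]-[G_{\ell}/C]+\sum_W\big([G_{\ell}/W]-[G_{\ell}/M_{\ell}]\big).\]
Both $[G_{\ell}/C]-[G_{\ell}/G_{\ell}]$ and the sum over $W$ have character $\sum_{\chi}\on{Ind}_{M_{\ell}}^{G_{\ell}}\chi$, where $\chi$ ranges over representatives of the $C$-orbits of non-trivial characters of $M_{\ell}$. So the marks of $b_{\ell}$ vanish at cyclic subgroups.

Let $G:=(M_2\oplus M_3)\rtimes C$, and inflate $b_2$ and $b_3$ to $G$. The subgroups of $G_{\ell}$ are $G_{\ell}$ itself, the conjugates of $C$, and the subgroups of $M_{\ell}$. Thus, for $q\neq\ell$, the $q$-hypoelementary subgroups of $G_{\ell}$ are cyclic. It follows that every hypoelementary subgroup of $G$ has cyclic image in $G_2$ or in $G_3$, and so $b_2b_3$ is a Conlon relation. Up to orbits with abelian stabilizers,
\[b_2b_3=[G/G]-[G/(M_2\rtimes C)]-[G/(M_3\rtimes C)].\]
Therefore $\phi(x_2+x_3)=\phi(x_2)+\phi(x_3)$. This shows that $\phi$ is a homomorphism, and in particular $3\phi=0$.

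Twisting a $C$-module $M$ by the automorphism $c\mapsto c^{-1}$ of $C$ does not change the isomorphism class of $M\rtimes C$. This twist exchanges the two primes above $2$. Hence $\phi(x)=\phi(-x)$ for all $x$, so $2\phi=0$. We conclude that $\phi=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BL} E. Becerra and E. Lupercio, \emph{Additive torsion in the Grothendieck ring of varieties}, arXiv:2612.41640.

\bibitem{BLB} C. Bessenrodt and L. Le Bruyn, \emph{Stable rationality of certain $\on{PGL}_n$-quotients}, Invent. Math. \textbf{104} (1991), 179--199.

\bibitem{Con} S. B. Conlon, \emph{Decompositions induced from the Burnside algebra}, J. Algebra \textbf{10} (1968), 102--122.

\bibitem{CR} C. W. Curtis and I. Reiner, \emph{Methods of representation theory, Vol. II}, Wiley, New York, 1987.

\bibitem{Dre} A. Dress, \emph{A characterisation of solvable groups}, Math. Z. \textbf{110} (1969), 213--217.

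\bibitem{Ek1} T. Ekedahl, \emph{The Grothendieck group of algebraic stacks}, arXiv:0903.3143.

\bibitem{Ek2} T. Ekedahl, \emph{A geometric invariant of a finite group}, arXiv:0903.3148.

\bibitem{Ganz} Ganz, \emph{Square-zero classes of infinite order in the dimension completion of the Grothendieck ring of varieties}, preprint, Hexagon 2612.05881v1, 2026. Cited following the account in \cite{BL}.

\bibitem{Mar} I. Martino, \emph{The Ekedahl invariants for finite groups}, J. Pure Appl. Algebra \textbf{220} (2016), 1294--1309.

\bibitem{MS} I. Martino and F. Scavia, \emph{Motivic classes of classifying stacks of some semi-direct products}, arXiv:1507.03486.

\bibitem{MP} J. Martino and S. Priddy, \emph{Stable homotopy classification of $BG^{\wedge}_p$}, Topology \textbf{34} (1995), 633--649. Correction, arXiv:1003.0924.

\bibitem{Rim} D. S. Rim, \emph{Modules over finite groups}, Ann. of Math. (2) \textbf{69} (1959), 700--712.

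\bibitem{Rok} K. R\"okaeus, \emph{The class of a torus in the Grothendieck ring of varieties}, Amer. J. Math. \textbf{133} (2011), 939--967.

\bibitem{Sal} D. J. Saltman, \emph{Noether's problem over an algebraically closed field}, Invent. Math. \textbf{77} (1984), 71--84.

\bibitem{Sca} F. Scavia, \emph{Motivic classes of classifying stacks of finite groups and unramified cohomology}, arXiv:2003.06995.

\bibitem{Ser} J.-P. Serre, \emph{Modules projectifs et espaces fibr\'es \`a fibre vectorielle}, S\'eminaire Dubreil, 1957/58, Expos\'e 23.

\bibitem{Tot} B. Totaro, \emph{The motive of a classifying space}, Geom. Topol. \textbf{20} (2016), 2079--2133.

\bibitem{Webb} P. J. Webb, \emph{A local method in group cohomology}, Comment. Math. Helv. \textbf{62} (1987), 135--167.

\end{thebibliography}

\end{document}
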